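# Non-coexistence and box-crossing without FKG

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a substitute for the FKG inequality in planar percolation that needs only finite energy and mixing. It has three main consequences.

1. Infinite primal and dual clusters cannot coexist in the full plane for any translation-invariant, finitely dependent, finite-energy percolation. This answers a question of Klausen and Kravitz.
2. Russo–Seymour–Welsh (RSW) theory holds for all symmetric, rapidly mixing, finite-energy models, with no correlation inequality and no small parameter. This includes the triangular Ising antiferromagnet for $|\beta|<\frac14\log 3$.
3. The uniform odd subgraph of $\mathbb Z^2$ does not percolate.

## 1. Introduction

We treat bond percolation on $\mathbb Z^2$ and site percolation on the triangular lattice together. Each lattice has unit edges, some of them horizontal, and a vertex at the origin. The *variables* are the edges in the bond case and the vertices in the site case.

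A *closed path* is a dual path crossing only closed edges (bond case), or a path of closed vertices (site case). The closed paths of a measure $\mu$ are the open paths of a dual measure $\mu^*$ on a copy of the same lattice. Distances are graph distances. We write $B(z,r)$ for a Euclidean disc, and $B(r)=B(0,r)$.

The measure $\mu$ is:

* *symmetric* if it is invariant under all automorphisms of the lattice;
* *deletion tolerant* if, for some $\delta>0$, each variable is closed with conditional probability at least $\delta$ given all the others;
* of *finite energy* if both $\mu$ and $\mu^*$ are deletion tolerant;
* *finitely dependent* if, for some $k$, any two sets of variables at distance more than $k$ are independent;
* *rapidly mixing* if, for some $\nu\ge1$ and all large $n$,
$$\tfrac12\mu(F)\le\mu(F\mid E)\le2\mu(F)\tag{Mix}$$
whenever $F$ depends on a set of variables of diameter at most $n$, and $E$ depends on finitely many variables at distance at least $(\log n)^\nu$ from that set.

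### Previous results

For positively associated (FKG) measures the theory is well developed. Non-coexistence goes back to Harris, to Zhang, and to Gandolfi, Keane and Russo [GKR]. Sheffield [S] proved it with no symmetry beyond translations; see also [DRT]. Köhler-Schindler and Tassion [KT] proved the RSW theorem for all symmetric FKG bond models on $\mathbb Z^2$.

Without FKG, the general results are much weaker.

* Häggström and Mester [HM] showed that translation invariance and finite energy allow coexistence.
* Klausen and Kravitz [KK] proved non-coexistence in a half-plane, and Timár [T] extended this to other planar graphs. Question 5.1 of [KK] asks for the full plane under finite dependence and finite energy.
* Muirhead, Rivera and Vanneuville [MRV] located the critical level of planar Gaussian fields. Their method uses sprinkling and does not reach the critical level itself.
* Beffara and Gayet [BG] proved box-crossing for self-dual Markov fields sufficiently close to a product measure. They asked whether one can go beyond this perturbative regime.

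### New results

**Theorem 1.** *Let $\mu$ be translation invariant, finitely dependent and of finite energy. Then almost surely the total number of infinite open clusters and infinite closed clusters is at most one.*

This answers Question 5.1 of [KK] affirmatively. Finite dependence cannot simply be dropped, by [HM]. Neither can finite energy, by the random walk web example in [KK].

**Theorem 2.** *Let $\mu$ be symmetric, rapidly mixing and deletion tolerant. Then exactly one of the following holds.*

*(a) The probability that a closed path joins $B(1)$ to the outside of $B(n)$ decays exponentially in $n$.*

*(b) For every $\lambda\ge1$ there is $c_\lambda>0$ such that, for large $n$, every axis-parallel rectangle with sides $n$ and $\lambda n$ is crossed lengthwise by a closed path with probability at least $c_\lambda$. Moreover, for some $c,C>0$ and all $1\le m\le n$,*
$$\mu\big(\text{an open path joins }B(m)\text{ to the outside of }B(n)\big)\le C(m/n)^c.\tag{1}$$

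**Corollary 3.** *Let $\mu$ be symmetric, rapidly mixing and of finite energy. Then either one colour percolates and the cluster radii of the other have exponential tails, or (b) holds for both colours. If $\mu$ is self-dual, then (b) holds for both colours.*

**Theorem 4.** *For $-\frac14\log3<\beta<0$, the Ising model on the triangular lattice satisfies (b) for both spins. In particular, all spin clusters are finite.*

The domain walls of this model form the loop $O(1)$ model with edge weight in $(1,\sqrt3)$. In this range, and at its endpoint $\sqrt3$, Crawford, Glazman, Harel and Peled [CGHP] showed that there is either a bi-infinite path or infinitely many loops around each face. They left RSW estimates open. Theorem 4 gives those estimates and excludes the bi-infinite path.

**Theorem 5.** *The uniform odd subgraph of $\mathbb Z^2$ satisfies (b). In particular, it has no infinite cluster.*

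This solves a problem posed in [HK]. The half-plane case was proved in [KK].

We do not treat models with long-range dependence, such as critical random-cluster models or the random plane wave. For the antiferromagnet with $\beta\le-\frac14\log3$, Corollary 3 reduces box-crossing to (Mix), which we do not prove in that range.

### The idea

Explore an open cluster, revealing a closed wall around it. Away from the wall the configuration is almost fresh. Suppose a fresh closed path runs towards the wall. By planarity, joining it to the wall requires closing only a bounded number of short gaps, which we call *gates*.

Under finite dependence, finite energy closes the gates at constant cost. Under (Mix) the gates have polylogarithmic size, and we close them using the crossing estimates themselves at a much smaller scale.

Exploring an extremal crossing and reflecting it is Russo's idea [R]. Removing a boundary layer from a random domain in order to apply mixing is also done in [BG]. The final comparison of aspect ratios in Section 3 follows [DRT].

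## 2. A substitute for the FKG inequality

We identify discs and rectangles with the sets of vertices they contain. We write $A^{+r}$ for the set of vertices within distance $r$ of $A$.

### 2.1 Domains

A *domain* is a finite nonempty vertex set $U$ such that $U$ and $U^c$ are both connected. The *variables of $U$* are the edges with both ends in $U$ (bond case), or the vertices of $U$ (site case).

Each edge of the edge boundary $\partial U$ has an inner end and an outer end. The duals of these edges form a simple closed curve, so $\partial U$ is cyclically ordered. The inner ends of consecutive edges are joined, around their common face, by a path in $U$ of length at most 2.

An *arc* is a set of consecutive edges of $\partial U$, possibly empty or all of $\partial U$. A proper arc is a dual path, so it is an arc of every domain whose boundary contains it. We write $\operatorname{dist}_U$ for distance along paths in $U$. The distance to an arc means the distance to its inner ends.

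Given a nonempty arc $J$, form a plane multigraph $G=G(U,J)$ by replacing $U^c$ with two adjacent vertices $j$ and $o$. The edges of $J$ end at $j$, and the other edges of $\partial U$ end at $o$.

We use the Jordan curve theorem in the following form, for a domain $X\subset U$.

**(P)** If distinct edges $e_1,e_2,e_3,e_4$ occur in this cyclic order on $\partial X$, then a path in $X$ joining the inner ends of $e_1,e_3$ meets every path in $X$ joining the inner ends of $e_2,e_4$. The same holds for outer ends and paths outside $X$, whether in the lattice or in $G$.

It has the following immediate consequence.

**(P′)** If two disjoint connected sets outside $X$ together contain all the outer ends of $\partial X$, then the edges of $\partial X$ ending in either one of them form an arc. The same holds for inner ends and subsets of $X$.

**Lemma 6.** *Let $S\subset U$ contain the inner ends of $J$, with $S\cup\{j\}$ connected in $G$. Then every component $U'$ of $U\setminus S$ is a domain. Both $\partial U'\setminus\partial U$ and $\partial U'\cap\partial U$ are arcs, and the latter is disjoint from $J$.*

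*Proof.* Every other component of $U\setminus S$ is adjacent to $S$. Hence $(U\setminus U')\cup\{j\}$ is connected, and $U'$ is a domain. Apply (P′) to this set and $\{o\}$. ∎

### 2.2 Exploration

A step from $u$ to a neighbour $v$ is *passable* if the edge $uv$ is open (bond case), or if $v$ is open (site case). A path is passable if all its steps are. So a passable path is open, except possibly for its first vertex in the site case.

We write "$A\to J$ in $U$" if a passable path in $U$, possibly of length zero, leads from $A$ to an inner end of $J$. An *outside event* for $U$ is an event of positive probability depending on finitely many variables, none of which is a variable of $U$.

To *explore $J$* is to condition on the set $S=\{v\in U:v\to J\text{ in }U\}$. Each value of $S$ is an event depending only on variables that have a vertex in $S$.

Suppose that $A$ is connected and $A\not\to J$. The component $U'$ of $U\setminus S$ containing $A$ is the *remaining domain*. It has three properties.

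* The value of $S$ is an outside event for $U'$.
* No step out of $U'$ along an edge of $\partial U'\setminus\partial U$ is passable.
* If $J_2$ is an arc of $\partial U$ disjoint from $J$, then $J_2\cap\partial U'$ is an arc, and $A\to J_2$ in $U$ if and only if $A\to J_2\cap\partial U'$ in $U'$.

For the third property, Lemma 6 shows that $J_2\cap\partial U'$ is the intersection of two subpaths of the path $\partial U\setminus J$.

Define the *sealing probability*
$$g(r,L)=\inf\mu(A\not\to J\text{ in }U\mid E).$$
The infimum is over all domains $U$, outside events $E$, arcs $J$ with at most $r$ edges, and connected sets $A\subset U$ with $\operatorname{dist}_U(A,J)\ge L$. Let $\hat g(r,L)\ge g(r,L)$ be the same infimum under the stronger condition $A^{+L}\subset U$.

If $\mu$ is deletion tolerant, closing the variables of $U$ at the inner ends of $J$ gives
$$g(r,L)\ge\delta^{4r}\qquad(L\ge1).\tag{2}$$

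### 2.3 Gates

A *collar of depth $d$* in $U$ is a set $N\subset U$ with one outgoing edge chosen at each of its vertices. We require that, following the chosen edges from any vertex of $N$, one leaves $U$ within $d$ steps and stays in $N$ until then.

Let $A\subset U\setminus N$ be connected, and let $V$ be its component in $U\setminus N$. Then $V$ is a domain.

For $e\in\partial V$, cross $e$ outwards and follow the chosen edges until leaving $U$. Let $\gamma_e\subset N$ be the set of collar vertices visited. The edge of $\partial U$ used to leave is the *root* of $e$. If $e\in\partial U$, then $\gamma_e$ is empty and $e$ is its own root. Paths $\gamma_e$ with different roots are disjoint.

For an arc $J$ of $\partial U$, let $\tilde J$ be the set of edges of $\partial V$ whose root is in $J$. Their paths lead to $j$ in $G$, and all the other paths lead to $o$. So $\tilde J$ is an arc, by (P′).

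**Lemma 7.** *Let $d\ge20$. The event $\{A\not\to\tilde J\text{ in }V\}$ can be partitioned into events $E'$, each of which comes with a domain $U'$ satisfying $A\subset U'\subset U$ and at most five disjoint arcs of $\partial U'$, called gates. These have the following properties.*

1. *$E'$ depends only on variables of $V$ that are not variables of $U'$.*
2. *Each gate has at most $d^3$ edges, and its inner ends are within $U$-distance 2 of $N$.*
3. *On $E'$, if $A\to J$ in $U$, then $A\to J'$ in $U'$ for some gate $J'$.*

*Proof.* We may assume that $J$ is nonempty. We first define a domain $V'$ and a nonempty arc $M$ of $\partial V'$.

*Case 1: $\tilde J\neq\emptyset$.* Explore $\tilde J$ in $V$. Let $E'$ be an outcome with $A\not\to\tilde J$, and let $V'$ be the remaining domain. Put $M=\partial V'\setminus\partial V$. No step out of $V'$ along $M$ is passable.

*Case 2: $\tilde J=\emptyset$.* Let $E'$ be the sure event. Extend $J$ in one direction until it first contains a root, and use this larger arc from now on. Put $V'=V$ and $M=\tilde J$, and declare $M$ to be a gate.

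We check property 2 for this gate. Its edges share one root, so there are at most $6(3d^2+3d+1)\le d^3$ of them. Their inner ends are adjacent to $N$, unless $M$ consists of the root itself. In that case the inner end of the root is in $V$, while the inner end of the preceding edge of $J$ is not. The path of length at most 2 between these two vertices must meet $N$.

*Construction of $U'$.* In both cases $I=\partial V'\setminus M$ is an arc contained in $\partial V\setminus\tilde J$. If $I$ is empty, take $U'=V'$, and the lemma follows. Otherwise let $e_1,e_2$ be the end edges of $I$, possibly equal, and set
$$Z=\gamma_{e_1}\cup\gamma_{e_2},\qquad Y=\{j\}\cup(V\setminus V')\cup\bigcup_{f\in\tilde J}\gamma_f.$$
The sets $Y$ and $Z\cup\{o\}$ are connected in $G$, and are disjoint from each other and from $V'$. The set $Y$ contains the outer ends of all edges of $M$ and of no edge of $I$.

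Let $U'$ be the component of $G\setminus(Y\cup Z\cup\{o\})$ containing $V'$. It is a domain, and property 1 holds because $U'\cap V=V'$.

*The edges from $U'$ to $Y$ are exactly those of $M$.* Any other such edge would start in $U'\setminus V'$. There would then be a path outside $V'$, running through $U'\setminus V'$ and then through $Y$, from the outer end of some $e\in I$ to the outer end of some $f\in M$. This path avoids $Z\cup\{o\}$, so $e\ne e_1,e_2$. Thus $e_1,e,e_2,f$ are in cyclic order. But $Z\cup\{o\}$ joins the outer ends of $e_1$ and $e_2$, contradicting (P).

*The edges from $U'$ to $Z$ form at most four arcs.* Every component of $G\setminus(U'\cup\{o\})$ contains $Y$ or a nonempty $\gamma_{e_i}$. So there are at most three components, and each is adjacent to $o$. By (P′), the edges from $U'$ to any one component form an arc. Removing the arc $M$ from these three arcs leaves at most four.

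Declare these arcs to be gates. They contain at most $12d$ edges in total, all incident to $N$, so property 2 holds.

Finally, take a passable path from $A$ to $J$ and prolong it to $j$. Its first edge out of $U'$ either leads to $Z$ or belongs to $M$. In Case 1 it cannot belong to $M$. So it belongs to a gate, which proves property 3. ∎

We can now seal the gates one at a time, exploring each before passing to the next. For any outside event $E$ for $U$, this gives
$$\mu(A\not\to J\text{ in }U\mid E)\ \ge\ g(d^3,L)^5\,\mu(A\not\to\tilde J\text{ in }V\mid E)\tag{3}$$
whenever $\operatorname{dist}_U(A,N)\ge L+2$.

### 2.4 The product inequality

Say that $d$ *decouples* $U$ if (Mix) holds whenever $F$ depends on a set of variables of $U$ and $E$ depends on finitely many variables at distance at least $d$ from that set. Put $U^\circ=\{v:\operatorname{dist}(v,U^c)>d\}$.

**Proposition 8.** *Let $L\ge d\ge20$, and suppose that $d$ decouples $U$. Let $J_1,\dots,J_m$ be disjoint arcs of $\partial U$, and let $A$ be connected with $A^{+6mL}\subset U$. Let $F_i$ be the event that no passable path in $U^\circ$ leads from $A^{+6mL}$ to within distance $d+1$ of an outer end of $J_i$. Then*
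$$\mu(A\not\to J_i\text{ in }U\text{ for all }i)\ \ge\ \prod_{i=1}^m\Big(\tfrac12\,\hat g(d^3,L)^5\,\mu(F_i)\Big).$$

*Proof.* Put $A_i=A^{+6(m-i)L}$ and $U_0=U$. At step $i$ we have a domain $U_{i-1}\supset A_{i-1}$, and we explore the arc $J=J_i\cap\partial U_{i-1}$. The step succeeds if $A_i\not\to J$ in $U_{i-1}$, and $U_i$ is then the remaining domain. If all steps succeed, the event on the left occurs.

It suffices to bound the probability that step $i$ succeeds, given the outcome $E$ of the earlier steps. This $E$ is an outside event for $U_{i-1}$.

Take as collar all vertices of $U_{i-1}$ within distance $d$ of its complement, with edges chosen along geodesics to the complement. Apply Lemma 7 to the set $A_i^{+5L}$, which avoids this collar. Since $V\subset U^\circ$, the event $\{A_i^{+5L}\not\to\tilde J\text{ in }V\}$ contains $F_i$. It depends on variables at distance at least $d$ from those of $E$. So its conditional probability is at least $\mu(F_i)/2$.

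Now seal the gates in turn, cutting them off from $A_i^{+4L},A_i^{+3L},\dots,A_i$ respectively. At each stage the current domain contains the $L$-neighbourhood of the current set. So each gate is sealed with conditional probability at least $\hat g(d^3,L)$.

On $E'$, the proof of property 3 in Lemma 7 applies to each path separately. Thus if $A_i$ reaches no gate, then $A_i\not\to J$. This gives the required bound. ∎

## 3. Proof of Theorem 1

In this section we use lattice coordinates, so in the site case rectangles are parallelograms. Put $\Lambda_r(x)=x+[-r,r]^2$. Let $p_{\rm h}(a,b)$ and $p_{\rm v}(a,b)$ be the probabilities of an open horizontal and an open vertical crossing of $R=[0,a]\times[0,b]$.

Finite dependence implies ergodicity. By the Burton–Keane theorem [BK], translation invariance and finite energy imply that each colour has at most one infinite cluster.

**Claim.** *If there is an infinite open cluster, then for some $n_0$ and all $a,b\ge n_0$,*
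$$\max\{p_{\rm h}(a+2,b),\ p_{\rm v}(a,b+2)\}\ge0.7.\tag{4}$$

*Proof.* Fix $d\ge20$ larger than the range of dependence. Let $U=[-d,a+d]\times[-d,b+d]$, so that $U^\circ=R$. Divide $\partial U$ into four arcs $J_i$, one for each side.

Proposition 8 with $L=d$, together with (2), gives a constant $\eta>0$ with the following property. It does not depend on $a$, $b$, $x$ or $r_0$.

> Let $r=r_0+24d+1$, let $\Lambda_r(x)\subset R$, and let $\Sigma$ be a set of sides. Suppose that, with probability at least $1-\eta$, we have $\Lambda_{r_0}(x)\to J_i$ in $U$ for some $i\in\Sigma$. Then some fixed side in $\Sigma$ is joined to $\Lambda_r(x)$ by an open path in $R$ with probability at least $0.9$.

Call such a side *good for $x$*. We choose three constants in turn.

* Choose $r_0$ so that $\Lambda_{r_0}(0)$ meets the infinite cluster with probability greater than $1-\eta/2$.
* By uniqueness, choose $s>r+3$ so that, with probability at least $0.9$, at most one open cluster of $\Lambda_s(0)$ meets both $\Lambda_{r+3}(0)$ and the boundary of $\Lambda_s(0)$.
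* Choose $t$ so that each of the four lines $\{x_i=\pm(s+d+1)\}$ is joined to $\Lambda_{r_0}(0)$ within $\Lambda_t(0)$ with probability at least $1-\eta$.

The last choice is possible because the infinite cluster meets every coordinate line. Indeed, the supremum and infimum of each coordinate over the cluster have translation-invariant laws, so they are infinite.

Let $a,b\ge n_0:=2s+t+1$ and $R'=[s,a-s]\times[s,b-s]$. Label every $x\in R'$ by a side that is good for it. When $x$ is on the boundary of $R'$, the choice of $t$ lets us take a side within coordinate distance $t$ of $x$. So no point on a side of $R'$ is labelled by the opposite side.

Allow diagonal steps in $R'$. Then either the points labelled "left" or "right" cross $R'$ horizontally, or the remaining points cross it vertically.

In the first case there are neighbours $x,x'$ labelled "left" and "right" respectively. Translate the event for $x'$ by $(2,0)$, and use the choice of $s$ around $x$. A union bound over these three events gives $p_{\rm h}(a+2,b)\ge0.7$. In the second case the same argument gives $p_{\rm v}(a,b+2)\ge0.7$. ∎

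Suppose that both colours percolate. Then (4) also holds for the closed crossing probabilities $p^*_{\rm h},p^*_{\rm v}$, and we may use the same $n_0$.

By finite energy, the probability of crossing a rectangle of fixed width lengthwise tends to zero as its length grows. So we can fix $b\ge n_0$ with $p_{\rm v}(n_0,b+2)<0.7$. By (4), there is then a largest $a\ge n_0$ with $p_{\rm h}(a+2,b)\ge0.7$. Applying (4) to $(a+1,b)$ gives $p_{\rm v}(a+1,b+2)\ge0.7$.

Open and closed paths cannot cross. Hence $p^*_{\rm v}(a,b+2)\le0.3$ and $p^*_{\rm h}(a+2,b)\le0.3$. This contradicts (4) for closed paths. ∎

## 4. From short crossings to circuits

In Sections 4 and 5, $\mu$ satisfies the hypotheses of Theorem 2 and **(a) fails**. Coordinates are Euclidean, $n$ is a large integer, and $c,C$ denote positive constants independent of $n$. Put
$$d=\lceil(3\log n)^\nu\rceil,\qquad \ell=\ell(n)=\lceil e^{(\log\log n)^2}\rceil,$$
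$$\kappa=\kappa(n)=\min\{g(d^3,\ell/2),\ g(\ell^2,\sqrt n)\}.$$
Then (Mix) holds at distance $d$ for sets of diameter at most $n^3$. We always apply Proposition 8 with $L=\lceil\sqrt n\rceil$, so that $\hat g(d^3,L)\ge\kappa$.

Let $\mathbb H$ be the set of vertices with $y\ge0$, and write $[s,t]_0=[s,t]\times\{0\}$. The *base line* is $y=-1/2$ in the bond case and $y=0$ in the site case. An *arm* is a closed path whose first vertex, its *foot*, lies on the base line, and whose other vertices lie strictly above it.

**Lemma 9.** *For each integer $H\ge1$ there is $c_H>0$ such that, for large $n$, with probability at least $c_H$ some arm with foot in $[-n,n]$ reaches height $Hn$.*

*Proof.* Let $q(n)$ be the probability that a closed path joins $B(n)$ to the outside of $B(10n)$.

A closed path from $B(1)$ to distance $Rn$, with $R$ large, yields a self-avoiding sequence of $\lfloor cR\rfloor$ points of the lattice dilated by $n$. The steps have length at most $3n$, and a translate of the event defining $q(n)$ occurs at each point. There are at most $C^R$ such sequences. Each contains $c'R$ points at mutual Euclidean distance at least $30n$. By (Mix), the closed path therefore exists with probability at most $C^R(2q(n))^{c'R}$.

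The constants here are absolute. Since (a) fails, we conclude that $q(n)\ge c$ for all large $n$.

Apply this at scale $Hn$, stopping the path when it leaves $B(10Hn)$. By rotation invariance, with probability at least $c/6$ it can be chosen to end above height $7Hn$. Take a lattice translate of the base line at a height between $Hn$ and $Hn+1$. The part of the path after its last visit to this line is a translated arm, with foot in a fixed interval of length $21Hn$. A union bound over the position of the foot finishes the proof. ∎

Let $\alpha(n)$ be the probability that no passable path in $\mathbb H$ leads from $[0,n]_0$ to height $1000n$.

**Lemma 10.** *For each large $n$, either $[-9n,9n]\times[0,400n]$ has a closed vertical crossing with probability at least $c$, or $\alpha(n)\ge c\kappa^5$.*

*Proof.* Follow the arm of Lemma 9, with $H=400$, until it reaches height $400n$ or one of the lines $x=\pm8n$. If it reaches that height first with probability at least $c_{400}/3$, the first alternative holds.

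Otherwise, reflect and translate. With probability at least $c$, some arm with foot in $[-8n,-6n]$ reaches $x=0$ while staying in $\{x>-15n,\ y\le400n\}$.

Let $Q=\mathbb H\cap\{x\le0\}$ and $D=[-16n,0]\times[0,800n]$. Let $J_0$ be the arc of edges from $D$ to $Q\setminus D$. The arm just described forces $[-5n,0]_0\not\to J_0$ in $D$.

*A symmetric domain.* Explore $J_0$, and fix an outcome $E$ on which $[-5n,0]_0\not\to J_0$. These outcomes have total probability at least $c$. Let $U_-$ be the remaining domain. Let $W$ be the arc of edges from $U_-$ to $Q\setminus U_-$, none of which is passable outwards.

Let $U$ be the union of $U_-$ and its mirror image in $x=0$. Both $U$ and $\mathbb H\setminus U$ are connected. So $U$ is a domain, and $\partial U$ consists of a *lower arc*, leading out of $\mathbb H$, and an *upper arc*.

The upper arc is a symmetric simple curve, so it meets the line $x=0$ exactly once. Its edges with midpoint in $x\le0$ are those of $W$. The other edges form an arc $J$.

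Put $A_1=[-5n,-4n]_0$ and $A_2=[-3n,-2n]_0$. If $A_i\not\to J$ in $U$, then no passable path in $\mathbb H$ from $A_i$ leaves $U$. By translation invariance it therefore suffices to prove
$$\max_{i=1,2}\mu(A_i\not\to J\text{ in }U\mid E)\ge c\kappa^5.\tag{5}$$

The folding map $(x,y)\mapsto(-|x|,|y|)$ does not increase distances, and it maps $\mathbb H\setminus U$ into itself. So from each vertex of $U_-$ there is a geodesic to $\mathbb H\setminus U$ that lies in $Q$.

*Case 1: $[-3n,3n]_0$ is within distance $\ell$ of $\mathbb H\setminus U$.* By symmetry and folding, there is a path $\pi$ in $U_-$, with at most $\ell$ vertices, from $[-3n,0]_0$ to an inner end of $W$. By (P), every path in $U$ from $A_1$ to $J$ meets $\pi$.

Consider the component of $A_1$ in $U\setminus\pi$. By Lemma 6, the edges from this component to $\pi$ form an arc. That arc has at most $6\ell\le\ell^2$ edges and lies at distance at least $\sqrt n$ from $A_1$. Hence $\mu(A_1\not\to J\mid E)\ge\kappa$.

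*Case 2: otherwise.* Let $N$ consist of the vertices of $U$ within distance $d$ of $\mathbb H\setminus U$. Choose the outgoing edges along geodesics in $\mathbb H$ to that set, staying in $Q$ when starting in $Q$.

The component $V$ of $A_2$ in $U\setminus N$ contains $[-3n,3n]_0$, so it is symmetric. Its boundary again consists of a lower arc and an upper arc, and the upper arc meets $x=0$ once. An upper edge with outer end in $Q$ has its root in $W$. So $\tilde J$ lies in the part of the upper arc where $x>0$.

Consider paths, in the dual lattice in the bond case, that start on the base line in $[-n,n]$, then stay above it, and run inside the curve $\partial V$ until they meet the upper arc. Let $F$ be the event that some such path ends in $x\le0$ and uses only closed variables on the way. This event depends only on variables of $V$.

An arm with foot in $[-n,n]$ that reaches height $900n$ forces $F$ or its mirror image. So $\mu(F)\ge c$ by Lemma 9. Every variable of $E$ has a vertex in $\mathbb H\setminus U$, so (Mix) gives $\mu(F\mid E)\ge c/2$.

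On $F$, the closed path separates $A_2$ from $\tilde J$ in $V$ and contains no vertex of $A_2$. Hence $A_2\not\to\tilde J$ in $V$. Since $\operatorname{dist}_U(A_2,N)\ge\ell-d\ge\ell/2+2$, inequality (3) gives (5). ∎

Put $K=20000$. Let $\psi(n)$ be the probability that no open path joins $B(n)$ to the outside of $B(Kn)$.

**Lemma 11.** *For large $n$, we have $\psi(n)\ge c\,\kappa(n)^C$.*

*Proof.* *A long crossing.* We first find an axis-parallel rectangle of width at most $w$ and length at least $20w$ that has a closed lengthwise crossing with probability at least $c\kappa^C$. In the first alternative of Lemma 10 we already have one, with $w=18n$.

In the second alternative, put $w=3000n$ and $U=[-12w,12w]\times[0,w]$. Let $A$ be the part with $|x|\le11w$ of a lattice row at height about $2000n$. Divide the lower arc of $\partial U$ into a bounded number of arcs $J_i$, each of horizontal extent at most $n/2$.

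Consider a path violating the event $F_i$ of Proposition 8. It stays on or above the $d$-th row, and it ends in a fixed segment of that row of length $n$. Reverse it and delete its last vertex. The result violates a translate of the event defining $\alpha(n)$. So $\mu(F_i)\ge\alpha(n)$.

By Proposition 8, with probability at least $c\kappa^C$ no open path in $U$ joins $A$ to the $x$-axis. The rectangle below $A$ then has a closed horizontal crossing.

*A circuit.* Now take $U=B(5w)$ and $A=B(n)$. Translate the long rectangle so that it cuts across $U$, with both long sides at distance between $w$ and $3w$ from the origin. A closed crossing of it separates $B(w/2)$ from the $(w/4)$-neighbourhood of a quarter of the circle bounding $U$.

Let $m\in\{4,6\}$ be the order of rotational symmetry of the lattice. Divide $\partial U$ into $m$ arcs of angle $2\pi/m$, one behind each rotated copy of the rectangle. Each $F_i$ then contains the corresponding crossing event. Proposition 8 gives the lemma. ∎

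## 5. Bounding the cost of sealing

For finitely dependent $\mu$ one can keep $d$ and $\ell$ bounded, and (2) already suffices. In general we need the following result. Write $\log_{(i)}$ for the $i$-fold iterated logarithm.

**Proposition 12.** *We have $\kappa(n)\to1$ as $n\to\infty$.*

*Proof.* **Step 1: circuits seal gates.** We show that for large $r$, with $n=3r$,
$$g(r,r^3)\ge\tfrac12\psi(n)\,\kappa(n)^5.\tag{6}$$

Take $U,A,J,E$ as in the definition of $g(r,r^3)$, with $J$ nonempty. Let $z$ be an inner end of $J$. Put $Y=\{v\in U:\operatorname{dist}_U(v,J)\le r^3/2\}$, a set of diameter at most $n^3$.

At every vertex of $U$ choose an edge leading closer to $U^c$. Follow these edges from each vertex of $Y$ that is within distance $d$ of $U^c$. The vertices of $U$ so visited form a collar $N$ of depth $d$. We have $\operatorname{dist}_U(A,N)\ge r^3/2-d\ge\ell/2+2$. Moreover, $V\cap Y$ is at distance more than $d$ from $U^c$.

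The inner ends of $\tilde J$ are within $U$-distance $d$ of $J$, so they lie in $B(z,n)$. Consider a self-avoiding passable path in $V$ from $A$ to $\tilde J$. Its last $\lfloor r^3/3\rfloor$ vertices form an open path in $V\cap Y$. These vertices are too numerous to fit in $B(z,Kn)$.

So $A\not\to\tilde J$ in $V$ whenever no open path in $V\cap Y$ joins $B(z,n)$ to the outside of $B(z,Kn)$. By (Mix), the latter event has conditional probability at least $\psi(n)/2$. Inequality (3) now gives (6).

**Step 2: a very slowly decaying bound.** Put
$$f(r)=\max_{1\le s\le r}\log\frac{3}{g(s,s^3)},$$
where $s$ runs over integers. This is finite by (2).

For large $n$ we have $\ell/2\ge d^9$ and $\sqrt n\ge\ell^6$. Hence $\kappa(n)\ge e^{-f(\ell^2)}$. Combining this with (6) and Lemma 11 gives
$$f(r)\le Cf\big(\ell(3r)^2\big)$$
for large $r$. Applying this twice gives $f(r)\le C^2f(\log r)$.

Therefore $f(r)$ grows at most exponentially in $\log^*r$, the number of logarithms needed to bring $r$ below 1. In particular $f(n)\le\log_{(5)}n$ for large $n$, and so
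$$g(s,s^3)\ge1/\log_{(4)}n\qquad\text{for all }s\le n.\tag{7}$$

**Step 3: repeated attempts.** For large $r$ and $L\ge r^3$, we claim that
$$1-g(r,L)\le\big(1-g(r,r^3)\big)\big(1-g(r^7,L-r^3)\big).\tag{8}$$

Take $U,A,J,E$ as in the definition of $g(r,L)$. Let $U'$ be the component of $A$ in $\{v\in U:\operatorname{dist}_U(v,J)\ge r^3\}$. By Lemma 6, $J'=\partial U'\setminus\partial U$ is an arc. It has at most $Cr^6\le r^7$ edges, and $\operatorname{dist}_{U'}(A,J')\ge L-r^3$.

If $A\to J$ in $U$, then both $U'\to J$ in $U$ and $A\to J'$ in $U'$. The first event has conditional probability at most $1-g(r,r^3)$. It depends on no variable of $U'$, because a witnessing path can be started at its last visit to $U'$. So we may condition on it when bounding the second event. This proves (8).

Iterate (8) along $r_i=r^{7^i}$ for as long as $2r_i^3\le L$. This produces at least $\log_7(\log L/\log r)-2$ factors of the form $1-g(r_i,r_i^3)$. For both pairs $(r,L)=(d^3,\ell/2)$ and $(r,L)=(\ell^2,\sqrt n)$, the number of factors is at least $c\log_{(3)}n$. By (7),
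$$1-\kappa(n)\le\exp\big(-c\log_{(3)}n/\log_{(4)}n\big)\longrightarrow0.\qquad∎$$

**Proof of Theorem 2.** If (a) fails, Lemma 11 and Proposition 12 give $\psi(n)\ge c$ for all large $n$. Applying (Mix) successively to the annuli at scales $m(3K)^i$ gives (1).

For the crossing estimate, take a rectangle of width $s$ and length $\lambda s$, and extend it by $s$ at both ends to form $U$. Let $A$ be a thin concentric rectangle spanning the original length, and put $n=\lfloor s/(10K)\rfloor$. Divide $\partial U$ into $O(\lambda)$ arcs of diameter at most $n/2$.

In Proposition 8, each $F_i$ contains a translate of the event defining $\psi(n)$. So with probability at least $c_\lambda$, no open path joins $A$ to the boundary of $U$. The original rectangle then has no open widthwise crossing, and hence has a closed lengthwise crossing. This proves (b).

Finally, (a) and (b) are incompatible, by a union bound over the starting point of a closed crossing. ∎

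**Proof of Corollary 3.** Apply Theorem 2 to $\mu$ and to $\mu^*$. Suppose (a) holds for one colour. By the Borel–Cantelli lemma, only finitely many circuits of that colour surround the origin, so the other colour percolates. Thus (a) cannot hold for both colours. If $\mu$ is self-dual, it therefore holds for neither. ∎

## 6. The Ising antiferromagnet: proof of Theorem 4

The weight of a spin configuration is $\exp(\beta\sum_{u\sim v}\sigma_u\sigma_v)$, and finite energy is clear. It suffices to show that the Gibbs measure is unique and rapidly mixing. Uniqueness makes it symmetric and self-dual, so Corollary 3 then applies. Both facts follow from known arguments, which we recall.

**Total variation mixing.** Let $\Delta\subset\Lambda$ be finite, with $\operatorname{dist}(\Delta,\Lambda^c)\ge t$. We claim that the laws on $\Delta$ under any two boundary conditions outside $\Lambda$ are within total variation distance
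$$C|\Delta|e^{-ct}.\tag{9}$$

Following Newman [N], retain each satisfied edge independently with probability $p=1-e^{-2|\beta|}$. Let $\phi$ be the wired random-cluster measure on $\Lambda$ with parameters $p$ and $q=2$. The retained edges have law $\phi$ conditioned on a decreasing event, namely that some spin configuration with the given boundary values satisfies them all.

Reveal the cluster of the boundary under $\phi$ one edge at a time. By the monotonicity of $\phi$, the two conditioned processes can be coupled to lie below it on the revealed edges. When the cluster is exhausted, the edges leaving it are absent in all three processes. The remaining spins then have the free Ising law under both boundary conditions, so they can be coupled to agree.

The value $\frac14\log3$ is the critical point of the ferromagnet. Below it, the probability under $\phi$ that a vertex is joined to a boundary at distance $t$ is at most $Ce^{-ct}$ [DRT]. This proves (9), and uniqueness follows.

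**Ratio mixing.** This step is due to Alexander [A]. Let $\Delta$ have diameter at most $n$, and put $t=\lceil(\log n)^2\rceil$. Let $\sigma$ be a configuration on $\Delta$. Let $\tau,\tau'$ be configurations on the vertices at distance at least $t$ from $\Delta$. Let $\zeta$ be a configuration on the vertices at distance exactly $\lfloor t/2\rfloor$. The Markov property gives
$$\mu(\sigma\mid\tau)=\mu(\sigma\mid\zeta)\,\frac{\mu(\zeta\mid\tau)}{\mu(\zeta\mid\sigma,\tau)}.$$

By (9), the four laws of $\zeta$ given $\tau$, $\tau'$, $(\sigma,\tau)$ and $(\sigma,\tau')$ are within $o(1)$ of one another in total variation, uniformly as $n\to\infty$. So for some $\zeta$ the four probabilities agree up to a factor $1+o(1)$. Hence $\mu(\sigma\mid\tau)\le2\mu(\sigma\mid\tau')$ for large $n$. This gives (Mix) with $\nu=2$. ∎

## 7. The uniform odd subgraph: proof of Theorem 5

Fix a perfect matching of $\mathbb Z^2$, and put independent fair bits on the faces. The state of an edge is the sum modulo 2 of its two face bits and its indicator in the matching. This defines the uniform odd subgraph $\mu$, in which every degree is 1 or 3.

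It is the unique law on odd subgraphs that is invariant under symmetric difference with finite cycles. So it is symmetric, and it is invariant under exchanging open and closed edges. Edge sets that share no face are independent, so we may take $d=20$ throughout.

The measure is not deletion tolerant. However, Proposition 8 and Lemma 9 do not use deletion tolerance. The proofs of Lemma 11 and Theorem 2 therefore give (b) once we establish three facts:

1. alternative (a) fails;
2. Lemma 10 holds with a constant in place of $\kappa$;
3. $\hat g(d^3,L)$ is bounded below for large $L$.

**1. Alternative (a) fails.** Consider a horizontal crossing of $[-2n,2n]\times[-n,n]$ by open edges, and a vertical crossing of $[-n,n]\times[-2n,2n]$ by closed edges of $\mathbb Z^2$ itself. These two events have equal probability. They are disjoint, because the two paths would meet at a vertex of open degree 2. (This non-crossing observation is from [KK].)

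So the first rectangle has a closed dual vertical crossing with probability at least $1/2$. This excludes (a).

**2. The constant in Lemma 10.** Construct $E,U,W,J$ and $A_2$ as in that proof. We show directly that $\mu(A_2\not\to J\mid E)\ge c$.

Call a face *used* if it borders an edge of $D$ that has an end in the explored set. Then $E$ depends only on the bits of used faces. Faces bordering $W$ are used. Faces with all four corners in $U$ are unused, and so are the faces just below $[-n,n]_0$.

Let $\mathcal P$ be the family of dual paths that start on the base line in $[-n,n]$, run inside the curve $\partial U$, and end on the left half of its upper arc. By Lemma 9 and symmetry, some path in $\mathcal P$ is closed with unconditional probability at least $c$.

The last face of each path in $\mathcal P$ is used, and all its other faces are unused. Let $F$ be the event that some path in $\mathcal P$ is closed except possibly for its last edge. Then $F$ is independent of $E$, and $\mu(F)\ge c$.

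Flip the bits of all unused faces. This preserves the measure, the event $E$, and the states of all non-final edges of paths in $\mathcal P$. It changes the state of every final edge. So, given $E$, some path in $\mathcal P$ is entirely closed with probability at least $c/2$. Such a path separates $A_2$ from $J$.

**3. Sealing.** We show that
$$\hat g(r,L)\ge2^{-8r-2}\qquad\text{for }L\ge30r.$$
The only obstruction to closing a cut is parity. We find two short cuts of opposite parity.

Let $A^{+L}\subset U$, and let $J$ be a nonempty arc with at most $r$ edges. Put $m=8r$ and $A'=A^{+m}$. Call $X$ *admissible* if $A'\subset X\subset U$, both $X$ and $U\setminus X$ are connected, and $U\setminus X$ contains the inner ends of $J$. By Lemma 6, such an $X$ is a domain, and $\operatorname{cut}(X):=\partial X\setminus\partial U$ is an arc.

The inner ends of $J$ lie in a connected subset of $U$ with at most $2r$ vertices. Deleting this subset and taking the component of $A'$ gives an admissible set with at most $m$ cut edges. Let $X$ be minimal under inclusion among admissible sets with at most $m$ cut edges.

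Since $X\supset A'$, we have $|\partial X|>m$. So the cut is a proper arc of $\partial X$, and it adjoins an edge of $\partial U$. Its inner ends are therefore within distance $2m+1$ of $U^c$, and none of them is in $A'$.

Let $v$ be the inner end of a middle edge of the cut. Let $X'$ be the component of $A'$ in $X\setminus\{v\}$, which is again admissible. The set $P=X\setminus X'$ is connected, and it is joined to $X'$ by $t\le3$ edges, all at $v$. By (P′), the edges of $\partial X$ with inner end in $P$ form an arc $\Gamma$. Minimality gives
$$m<|\operatorname{cut}(X')|=|\operatorname{cut}(X)|+t-|\Gamma\cap\operatorname{cut}(X)|.$$
Hence $|\Gamma\cap\operatorname{cut}(X)|\le2$ and $|\operatorname{cut}(X)|\ge m-1\ge7$.

The arc $\Gamma$ contains a middle edge of the cut, so it cannot reach either end of the cut. Thus $\Gamma\subset\operatorname{cut}(X)$. It follows that $P$ has at most five boundary edges, none of them in $\partial U$. A finite set of two or more vertices has at least six boundary edges, so $P=\{v\}$. We have shown that
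$$|X'|=|X|-1,\qquad\partial X'\cap\partial U=\partial X\cap\partial U,$$
and that both cuts have at most $m+2$ edges.

Condition on all edges that are not variables of $U$. Since all degrees are odd, the number of open edges in $\partial X$ has the parity of $|X|$, and likewise for $X'$. So one of the two cuts, determined by the conditioning, has an even number of open edges.

Both sides of this cut are connected in $U$. Any two of its edges therefore lie on a cycle in $U$ that contains no other edge of the cut. Taking symmetric differences with these cycles shows that all even configurations on the cut are equally likely.

The cut is thus entirely closed with probability at least $2^{-m-2}$, and in that case $A\not\to J$. This proves the third fact, and with it Theorem 5. ∎

## References

[A] K. S. Alexander, *On weak mixing in lattice models*, Probab. Theory Related Fields 110 (1998).

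[BG] V. Beffara and D. Gayet, *Percolation without FKG*, arXiv:1710.10644 (revised version).

[BK] R. M. Burton and M. Keane, *Density and uniqueness in percolation*, Comm. Math. Phys. 121 (1989).

[CGHP] N. Crawford, A. Glazman, M. Harel and R. Peled, *Macroscopic loops in the loop O(n) model via the XOR trick*, arXiv:2001.11977.

[DRT] H. Duminil-Copin, A. Raoufi and V. Tassion, *Sharp phase transition for the random-cluster and Potts models via decision trees*, Ann. of Math. 189 (2019).

[GKR] A. Gandolfi, M. Keane and L. Russo, *On the uniqueness of the infinite occupied cluster in dependent two-dimensional site percolation*, Ann. Probab. 16 (1988).

[HK] U. T. Hansen and F. R. Klausen, *Strict monotonicity, continuity and bounds on the Kertész line for the random-cluster model on $\mathbb Z^d$*, J. Math. Phys. 64 (2023).

[HM] O. Häggström and P. Mester, *Some two-dimensional finite energy percolation processes*, Electron. Commun. Probab. 14 (2009).

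[KK] F. R. Klausen and N. Kravitz, *Half-plane non-coexistence without FKG*, arXiv:2602.12261.

[KT] L. Köhler-Schindler and V. Tassion, *Crossing probabilities for planar percolation*, arXiv:2011.04618.

[MRV] S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. Köhler-Schindler, *The phase transition for planar Gaussian percolation models without FKG*, arXiv:2010.11770.

[N] C. M. Newman, *Disordered Ising systems and random cluster representations*, in Probability and Phase Transition, Kluwer (1994).

[R] L. Russo, *A note on percolation*, Z. Wahrsch. Verw. Gebiete 43 (1978).

[S] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).

[T] Á. Timár, *Parabolic-hyperbolic dichotomy through half-plane coexistence*, arXiv:2603.13642.
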